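\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\EXP{{\mathbb{E}}}
\def\PROB{{\mathbb{P}}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\HH{\mathbb H}
\def\cB{{\mathcal{B}}}
\def\cG{{\mathcal{G}}}
\def\cH{{\mathcal{H}}}
\def\cK{{\mathcal{K}}}
\def\cM{{\mathcal{M}}}
\def\cW{{\mathcal{W}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title[Edges and fluctuations of the limit shape]
{Flat edges and Gaussian fluctuations of the limit shape for
periodic stochastic dispersion.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

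\begin{abstract}
By a theorem of Dolgopyat, Kaloshin and Koralov, the region swept by a
curve in a periodic incompressible stochastic flow on the plane has a
convex non random limit shape. We show, under the same hypotheses, that
this shape has a flat edge in every rational direction. Its boundary is
therefore a $C^1$ curve which is nowhere strictly convex, and its extreme
points form a Cantor set. We also find the next term of the asymptotics:
the swept region deviates from the scaled limit shape by $\sqrt t$ times
a Gaussian field on the circle of directions.
\end{abstract}
\maketitle

\section{introduction.}

A pollutant released into an incompressible random flow with zero mean
spreads on two different scales. The bulk of its mass is at distance of
order $\sqrt t$ from the source, where it has a Gaussian profile
\cite{DKK1}. Its outermost points are at distance of order $t$, as was
proved by Cranston, Lisei, Scheutzow and Steinsaltz (\cite{CSS1},
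\cite{CSS2}, \cite{LS}, \cite{SS}). For periodic flows on the plane,
Dolgopyat, Kaloshin and Koralov \cite{DKK2} showed that on the linear
scale the polluted region has a deterministic convex shape. A weak form
of this result for planar isotropic flows is due to van Bargen
\cite{vB}. A shape theorem leaves two questions: what the shape looks
like, and how the random set fluctuates around it. We take up both of
them in the setting of \cite{DKK2}, where we know of no earlier results
on either.

Let $\phi_{s,t}$ be the flow of diffeomorphisms of $\R^2$ defined by
\begin{equation}\label{SF}
dz_t=\sum_{k=1}^d X_k(z_t)\circ d\theta_k(t)+X_0(z_t)\,dt .
\end{equation}
Here $\theta_1,\dots,\theta_d$ are independent Brownian motions, and the
fields $X_k$ are smooth, $\Z^2$-periodic and divergence free. They are
subject to Assumptions (A)--(E) of \cite{DKK2}, which we recall in
Section \ref{asm}. Throughout, $\Omega$ is a bounded set containing a
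non constant continuous curve, and
\[
\Omega_t=\phi_{0,t}(\Omega),\qquad
\cW_t=\cW_t(\Omega)=\bigcup_{s\le t}\Omega_s .
\]
The Shape Theorem of \cite{DKK2} provides a non random compact convex
set $\cB$, with the origin in its interior, such that for every such
$\Omega$ and every $\eps>0$, almost surely
\begin{equation}\label{shape}
(1-\eps)t\cB\subset\cW_t(\Omega)\subset(1+\eps)t\cB
\quad\text{for all large }t .
\end{equation}

Our first result describes the boundary of $\cB$.

\begin{theorem}{\rm (The Edge Theorem)}\label{t1}
Under Assumptions (A)--(E), for every non zero $p\in\Z^2$ the boundary
of $\cB$ contains a segment of positive length with outer normal $p$.
Moreover, $\partial\cB$ is a $C^1$ curve, each of its arcs contains a
segment, and the extreme points of $\cB$ form a Cantor set.
\end{theorem}

Thus the direction of the tangent to $\partial\cB$ is a devil's
staircase: it is continuous, and it is locally constant on an open dense
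set.

The second result sharpens (\ref{shape}). For a bounded set $K$ let
$h_K(\ell)=\sup_{z\in K}\ell\cdot z$, $\ell\in S^1$, be its support
function. Let $d_H$ be the Hausdorff distance, and put
\[
\cK_t=\conv\{\phi_{0,t}(z)-z:\ z\in\R^2\}.
\]

\begin{theorem}{\rm (The Fluctuation Theorem)}\label{t2}
Under Assumptions (A)--(E) there are a constant $C$ and a continuous
centered Gaussian field $\zeta$ on $S^1$, neither depending on $\Omega$,
with the following properties.

(a) Almost surely, $d_H(\Omega_t,\cK_t)+d_H(\cW_t,\cK_t)\le C\log^2t$
for all large $t$.

(b) $|\EXP h_{\cK_t}(\ell)-t\,h_\cB(\ell)|\le C$ for all $t\ge0$ and
$\ell\in S^1$.

(c) As $t\to\infty$, the function $(h_{\cW_t}-t\,h_\cB)/\sqrt t$
converges to $\zeta$ in distribution in $C(S^1)$, and
$d_H(\cW_t,t\cB)/\sqrt t$ converges in distribution to $\max|\zeta|$.
The variance of $\zeta(\ell)$ is positive for every $\ell$.
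\end{theorem}

Theorem \ref{t1} is in contrast with other models of random growth. The
limit shape of a periodic branching diffusion is $C^2$ and strictly
convex \cite{Ar}. In first passage percolation strict convexity is
expected for continuous weights \cite{ADH}; it is obtained for
exponential weights on $\Z^2$ in the recent preprint \cite{OA}. The flat
edges known there are those found by Durrett and Liggett \cite{DL}.
They are four in number, and come from an atom at the minimal weight.

The set $\cB$ is also a random analogue of the rotation set of a torus
homeomorphism \cite{MZ}, which is generically a polygon \cite{Pa}. A
singularity at every rational direction is familiar instead from
Aubry--Mather theory \cite{Ma}. We do not know whether the edges of
Theorem \ref{t1} make up the whole length of $\partial\cB$, or whether
there can be edges of irrational slope.

In Section \ref{aux} we show that the time one map of (\ref{SF}) comes
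close to any composition of Hamiltonian flows with positive probability.
Any prescribed family of such maps is therefore imitated at a positive
fraction of all times.

The edges are constructed in Section \ref{edges}. For $p=(1,0)$ we
prescribe maps, called gates, which preserve a periodic family of
vertical strips and stir each of them. Between two gates the rightmost
part of the set advances by a whole number of strips. Hence many
trajectories can be exactly tied for the lead. We show that a positive
fraction of the gates add new ties above or below the old ones, so that
the part of the set in the leading strip has height of order $t$. In
Section \ref{fluct} a second family of maps is used to join arbitrary
trajectories at a small cost, which leads to Theorem \ref{t2}.

Several ideas are borrowed from random walks on hyperbolic spaces (see
\cite{BHMMW} for a link between such spaces and rotation sets). Our
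families of maps play the role of the Schottky sets of \cite{BMSS}. The
selection of gates is a variant of Gou\"ezel's pivotal times \cite{Go}.
The passage from almost additivity to a central limit theorem follows
Mathieu and Sisto \cite{MS}, and the use of support functions in limit
theorems for random sets is classical \cite{We}. None of the results of
these papers is needed in the proofs.

\section{nondegeneracy assumptions.}\label{asm}

The hypotheses of \cite{DKK2} are as follows.

(A) The Lie algebra generated by $X_1,\dots,X_d$ spans $\R^2$ at every
point.

(B) The Lie algebra generated by the fields $(X_k(z),X_k(z'))$,
$1\le k\le d$, spans $\R^4$ at every point $(z,z')$ with
$z-z'\notin\Z^2$.

(C) The Lie algebra generated by the fields which $X_1,\dots,X_d$ induce
on the unit tangent bundle spans the tangent space of this bundle at
every point.

(D) Each of $X_0,\dots,X_d$ has zero mean over $\T^2=\R^2/\Z^2$. Thus
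$X_k=\nabla^\perp H_k$ for a periodic stream function $H_k$.

(E) For $1\le k\le d$ the function $H_k$ is a Morse function on $\T^2$
with distinct critical values.

In \cite{DKK2} the condition on $X_0$ includes the terms
$(X_k\cdot\nabla)X_k$. They have zero mean because $X_k$ is divergence
free, so this makes no difference. We use (C) and (E) only through
(\ref{shape}).

We now fix the notation. The maps $\phi_{s,t}$ preserve area and commute
with integer translations. We call $f_j=\phi_{j-1,j}$ the {\it $j$-th
step}. The steps are independent and identically distributed, and so are
the variables
\[
\Delta_j=\sup_{z\in\R^2}\ \sup_{j-1\le s\le j}|\phi_{j-1,s}(z)-z| .
\]
By \cite{CSS2} (see also \cite{LS}), $\EXP e^{r\Delta_1}<\infty$ for
every $r$. Let
\[
K_{s,t}=\{\phi_{s,t}(z)-z:\ z\in\R^2\},\qquad h_{s,t}=h_{K_{s,t}} .
\]
These sets are compact, and for $r\le s\le t$
\begin{equation}\label{sub}
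K_{r,t}\subset K_{r,s}+K_{s,t},\qquad 0\in\conv K_{s,t}.
\end{equation}
To see the second statement, integrate (\ref{SF}) over the initial point
in $Q=[0,1]^2$. By (D) and the invariance of area,
$\int_Q(\phi_{s,t}(z)-z)\,dz=0$.

By Kingman's theorem $h_{0,n}(\ell)/n$ converges almost surely and in
$L^1$ to a constant $h(\ell)\ge0$. The convergence is uniform in $\ell$,
since $h_{0,n}$ has Lipschitz constant at most
$\Delta_1+\dots+\Delta_n$. As $d_H(\phi_{0,t}(Q),K_{0,t})\le\sqrt2$, the
support function of $\cW_t(Q)$ is $th+o(t)$. Comparing with
(\ref{shape}) we get $h=h_\cB$. Therefore
\begin{equation}\label{lln}
n^{-1}\conv\phi_{0,n}(Q)\to\cB\ \text{ almost surely},\qquad
n^{-1}\EXP h_{0,n}\to h_\cB .
\end{equation}

Below, $B(r)$ is the closed disc of radius $r$ about the origin. The
letters $C$ and $c$ denote positive constants which depend only on the
flow and may change from line to line.

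\section{Auxiliary statements.}\label{aux}

\subsection{Support of the flow.}
Let $\cG$ be the group of homeomorphisms of $\R^2$ which commute with
integer translations. It is a topological group for the distance
$\|f-g\|=\sup_z|f(z)-g(z)|$. For $H\in C^\infty(\T^2)$ let
$\Phi^s_H\in\cG$ be the flow of $\nabla^\perp H$, and let $\cH$ be the
subgroup generated by all the maps $\Phi^s_H$.

\begin{proposition}\label{support}
For any $t>0$, $g\in\cH$ and $\eps>0$ we have
$\PROB\{\|\phi_{0,t}-g\|<\eps\}>0$.
\end{proposition}

Density theorems for particular families of Hamiltonians can be found in
\cite{BT} and \cite{AK}. To treat general fields we adapt the classical
proof that a doubly transitive action is irreducible on functions with
zero mean.

\begin{proof}
Let $\cG_0$ be the closed subgroup of $\cG$ generated by the flows of
$X_1,\dots,X_d$. By the Stroock--Varadhan support theorem for flows
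(\cite{Ku}, Section 5.7), the support of the law of $\phi_{0,t}$
contains the time $t$ map of $\dot z=X_0(z)+\sum_k u_k(s)X_k(z)$ for all
piecewise constant controls $u_k$. Applying large controls during a
short initial interval, and zero controls afterwards, we see that the
support contains $\Phi^t_{H_0}\cG_0$. So it suffices to prove that
$\cH\subset\cG_0$, that is, that
\[
\cM=\{H\in C^\infty(\T^2):\ \Phi_H^s\in\cG_0\text{ for all }s\}
\]
is all of $C^\infty(\T^2)$.

By the Trotter product formula, $\cM$ is a linear subspace. It is closed
in $C^\infty$ and contains $1,H_1,\dots,H_d$. If $H,F\in\cM$, then
$H\circ\Phi^s_F\in\cM$, because its flow is the flow of $H$ conjugated
by $\Phi^s_F$. Differentiating in $s$ shows that $\cM$ is closed under
Poisson brackets.

We first prove that $\cM$ is dense in $L^2(\T^2)$. The orthogonal
projection $\Pi$ onto its closure commutes with the unitary operators
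$u\mapsto u\circ\Phi^s_{H_k}$, $1\le k\le d$. Hence the Schwartz kernel
of $\Pi$ is annihilated by the divergence free fields
$(X_k(z),X_k(z'))$, and by all their brackets. By (B) the kernel equals
a constant $a$ on the complement of the diagonal in $\T^2\times\T^2$,
which is connected.

Put $Lu=\Pi u-a\int u$. Then $\langle Lu,v\rangle=0$ for smooth $u,v$
with disjoint supports. As $L$ is bounded, the same holds for all
$u,v\in L^2$ with $uv=0$. So for a measurable set $A$ the function
$L1_A$ vanishes outside $A$, and $L1_{A^c}$ vanishes on $A$. Thus
$L1_A=1_AL1=(1-a)1_A$, and $\Pi u=(1-a)u+a\int u$ for all $u$. Since
$\Pi$ fixes a non zero function with zero mean, $a=0$ and $\Pi$ is the
identity.

To pass from $L^2$ to $C^\infty$, use (A) to choose
$F_1,\dots,F_r\in\cM$ such that the fields $\nabla^\perp F_i$ span
$\R^2$ at every point. For $b\in\R^r$ let
$g_b=\Phi^1_{b_1F_1+\dots+b_rF_r}$. Set
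\[
S_\eps u=\int u\circ g_b\ \chi_\eps(b)\,db,
\]
where $\chi_\eps$ is a smooth probability density supported in
$\{|b|\le\eps\}$. Then $S_\eps\cM\subset\cM$, and $S_\eps u\to u$ in
$C^\infty$ for smooth $u$. The map $(z,b)\mapsto(z,g_b(z))$ is a
submersion for small $b$. Hence for small $\eps$ the operator $S_\eps$
has a smooth kernel, and is continuous from $L^2$ to $C^\infty$. Any
smooth $u$ is an $L^2$ limit of elements of $\cM$. So $S_\eps u\in\cM$,
and therefore $u\in\cM$.
\end{proof}

\subsection{Marked steps.}

\begin{lemma}\label{mark}
Let $\mu$ be a probability measure on a compact metric space $\Lambda$,
let $\lambda\mapsto g_\lambda\in\cH$ be continuous, and let $\eps>0$.
There is $\kappa>0$ for which, on an enlarged probability space, one can
define labels $\lambda_j\in\Lambda\cup\{*\}$ so that
\begin{itemize}
\item the pairs $(f_j,\lambda_j)$ are independent and identically
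distributed;
\item $\PROB\{\lambda_j\ne*\}=\kappa$;
\item given that $\lambda_j\neq*$, the label has law $\mu$ and
$\|f_j-g_{\lambda_j}\|<\eps$.
\end{itemize}
\end{lemma}

The steps with $\lambda_j\ne*$ will be called {\it marked}.

\begin{proof}
Let $\nu$ be the law of $f_1$, and $O_\lambda$ the open $\eps$-ball about
$g_\lambda$ in $\cG$. By Proposition \ref{support} and compactness,
$\kappa=\inf_\lambda\nu(O_\lambda)>0$. Given $f_j$, the measure
$\kappa\,\nu(O_\lambda)^{-1}1_{O_\lambda}(f_j)\,\mu(d\lambda)$ has mass
at most one. Assign the remaining mass to $*$, and draw $\lambda_j$ from
the resulting law, independently for different $j$.
\end{proof}

\subsection{Continua.}
A {\it continuum} is a non empty compact connected set. Write $z=(x,y)$.
The {\it width} and the {\it height} of a set are the diameters of its
projections to the $x$-axis and the $y$-axis. We use two standard facts
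of plane topology.

(T1) If a continuum $\gamma$ is not contained in a closed set $A$, then
every component of $\gamma\cap A$ meets $\partial A$. In particular, a
continuum which meets both boundary lines of a closed strip contains a
continuum which lies in the strip and meets both lines.

(T2) Let $I$ and $J$ be compact intervals. A continuum in $\R\times J$
whose $x$-projection contains $I$ intersects every continuum in
$I\times\R$ whose $y$-projection contains $J$.

\section{Flat edges.}\label{edges}

We may assume that $p$ is primitive. A change of coordinates in
$SL_2(\Z)$ preserves our assumptions and acts linearly on $\cB$. So it
is enough to construct an edge with outer normal $p=(1,0)$. In this
section $\delta=10^{-3}$.

\subsection{Gates.}
There is a map $\rho\in\cH$ which sends every square $Q+n$, $n\in\Z^2$,
to itself, and acts on $[\delta,1-\delta]^2+n$ as a quarter turn about
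the center. Indeed, let $H=\sin\pi x\,\sin\pi y$ on $Q$, and let
$\tau(r)$ be the period of the closed stream line $\{H=r\}$. As the
maximum of $H$ is non degenerate, $\tau$ extends smoothly to $(0,1]$.
Take a smooth $\chi$ which vanishes near $0$ and satisfies
$\chi'=\tau/4$ on $[\sin^2\pi\delta,1]$, and extend $\chi(H)$
periodically. Its stream lines through $[\delta,1-\delta]^2$ have period
$4$. The quarter turn preserves them and commutes with the flow. Hence
$\rho=\Phi^1_{\chi(H)}$ is as required.

Next fix a smooth $1$-periodic function $\omega$ with zero mean such that
\[
\omega=0\ \text{ on }[3\delta,1-3\delta],\qquad
\omega(2\delta)=\omega(1-2\delta)=1 .
\]
For $\lambda=(\xi,N)\in\Lambda=[0,1]\times[0,16/\delta]$ define elements
of $\cH$ by
\[
\sigma_\lambda(x,y)=(x,\,y+N\omega(x-\xi)),\qquad
\rho_\lambda(z)=\rho(z-(\xi,0))+(\xi,0).
\]
Apply Lemma \ref{mark} to
$g_\lambda=\sigma_\lambda\rho_\lambda\sigma_\lambda$ and the uniform
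measure on $\Lambda$. We take $\eps$ so small that
$\|f-g_\lambda\|<\eps$ implies
$\|\sigma_\lambda^{-1}f\sigma_\lambda^{-1}-\rho_\lambda\|<\delta$.

Let $t_1<t_2<\dots$ be the marked steps. The step $t_j$, together with
its label, is the {\it $j$-th gate}. We denote its label by
$(\xi_j,N_j)$ and the corresponding maps by $\sigma_j$ and $\rho_j$.
Thus
\begin{equation}\label{gate}
f_{t_j}=\sigma_je_j\sigma_j,\qquad\|e_j-\rho_j\|<\delta .
\end{equation}
Until the end of Subsection \ref{head} we condition on the sequence
$(t_j)$ and on all the unmarked steps. The gates are then independent,
and their labels are uniform on $\Lambda$.

\subsection{Growth of the head.}\label{head}
Let $U_j=\phi_{0,t_j-1}(Q)$ be the image of the square just before the
$j$-th gate. Let $a_j$ be the maximum of $x$ on $U_j$, and define
$b_j\in\xi_j+\Z$ by $b_j\le a_j<b_j+1$. The continuum $U_j$ contains two
points which differ by $(1,0)$, so it meets $\{x<b_j\}$. Consider the
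condition

\smallskip
(G1) $\ b_j+3\delta\le a_j\le b_j+1-3\delta$.
\smallskip

\noindent
When it holds, we call $U_j\cap\{x\ge b_j+3\delta\}$ the {\it head} of
$U_j$ and denote its height by $w_j$. Let $P_j^+$ and $P_j^-$ be the
highest and the lowest points of the head (the leftmost ones in case of
a tie). Let $\gamma_j^\pm$ be the component of
$U_j\cap\{x\ge b_j+2\delta\}$ containing $P_j^\pm$. The gate is
{\it good} if it satisfies (G1) and

\smallskip
(G2) both $\sigma_j(\gamma_j^+)$ and $\sigma_j(\gamma_j^-)$ have height
at least $8$.

\begin{proposition}\label{growth}
Almost surely, for all large $n$ there is a good gate $j\in[n/4,n]$ with
$w_j\ge n/2-2$.
\end{proposition}

For the proof we need a relation between two gates and two lemmas about
it. Given $i<j$, let $\psi=\phi_{t_i,t_j-1}$ be the composition of all
the steps strictly between these gates. Put
\[
F(a)=\max\{x(\psi(z)):\ x(z)\le a\}.
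\]
The maximum is attained because $\psi(z)-z$ is periodic. Since $\psi$ is
an open map, it is attained only on the line $x=a$. The function $F$ is
increasing, and $F(a+1)=F(a)+1$.

Let $P$ be a point where the maximum is attained for $a=\xi_i-3\delta$,
say the lowest one with $y\ge0$. Let $R$ be the horizontal ray going to
the right from $\psi(P)$. The curve $\psi^{-1}(R)$ starts at $P$, its
other points satisfy $x>\xi_i-3\delta$, and $x\to+\infty$ along it. Let
$\beta$ be its initial arc, up to the first point on the line
$x=\xi_i-2\delta$. We say that $i$ and $j$ are {\it linked} if

\smallskip
(L1) the interval $(F(\xi_i-3\delta),F(\xi_i+\delta)]$ contains no point
of $\xi_j+3\delta+\Z$;

(L2) $\sigma_i^{-1}(\beta)$ has height at least $8$.
\smallskip

\noindent
This event depends only on the gates $i,i+1,\dots,j$.

\begin{lemma}\label{prob}
(a) Given the earlier gates, a gate fails to be good with probability at
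most $8\delta$.

(b) Given all the other gates, $i$ and $j$ fail to be linked with
probability at most $5\delta$.
\end{lemma}

\begin{proof}
(a) The earlier gates determine $U_j$, so (G1) fails with probability
$6\delta$. Fix $\xi_j$ for which it holds. By (T1), $\gamma_j^\pm$
contains a point on the line $x=b_j+2\delta$. The map $\sigma_j$ raises
this point by $N_j$ and fixes $P_j^\pm$. Hence the values of $N_j$ for
which $\sigma_j(\gamma_j^\pm)$ has height less than $8$ lie in an
interval of length $16$. This has probability at most $\delta$ for each
sign.

(b) The other gates determine $\psi$. Integrating first over $\xi_j$, we
see that (L1) fails with probability at most
\[
\int_0^1\bigl(F(\xi+\delta)-F(\xi-3\delta)\bigr)\,d\xi=4\delta,
\]
where we used that $F(a)-a$ is periodic. Given $\xi_i$, the arc $\beta$
is fixed. The map $\sigma_i^{-1}$ fixes one of its ends and lowers the
other by $N_i$. So (L2) fails with probability at most $\delta$.
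\end{proof}

\begin{lemma}\label{gain}
If the gates $i<j$ are good and linked, then $w_j\ge w_i+2$.
\end{lemma}

\begin{proof}
Move the origin so that $b_i=0$. Replace $P$, $R$ and $\beta$ by their
translates by one horizontal integer vector, so that $P$ lies on the
line $x=1-3\delta$. Let $I=[2\delta,1-2\delta]$.

We first show that
\begin{equation}\label{ray}
R\subset\{x\ge b_j+3\delta\}.
\end{equation}
The half plane $\{x\le1\}$ contains $U_i$ and is preserved by $\sigma_i$
and $\rho_i$. Since $\sigma_i$ does not change $x$, (\ref{gate}) gives
$f_{t_i}(U_i)\subset\{x\le1+\delta\}$. Together with (G1) for the gate
$j$, this yields
\[
b_j+3\delta\le a_j\le F(1+\delta).
\]
By (L1) the number $b_j+3\delta$ is not in
$(F(1-3\delta),F(1+\delta)]$. So it is at most
$F(1-3\delta)=x(\psi(P))$, which is (\ref{ray}).

Next we follow the two ends of the head through the gate $i$. The
continuum $\sigma_i(\gamma_i^\pm)$ lies in $I\times\R$, contains
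$P_i^\pm$, and has height at least $8$. Hence its $y$-projection
contains an interval $[m^\pm,m^\pm+1]$ with
\[
m^\pm\in\Z,\qquad|m^\pm-y(P_i^\pm)|\le2 .
\]
By (T1) it has a subcontinuum which lies in the rectangle
$I\times[m^\pm+\delta,m^\pm+1-\delta]$ and meets its top and bottom
sides. On this rectangle $\rho_i$ is a quarter turn. The image of the
subcontinuum under $\rho_i$ thus lies in $\R\times(m^\pm+I)$ and has
$x$-projection $[\delta,1-\delta]$. By (\ref{gate}), its image under
$e_i$ is a continuum
\[
E^\pm\subset e_i\sigma_i(U_i)\cap\bigl(\R\times[m^\pm,m^\pm+1]\bigr)
\]
whose $x$-projection contains $I$.

The arc $\sigma_i^{-1}(\beta)$ lies in $I\times\R$. By (L2) its
$y$-projection contains $[k,k+7]$ for some integer $k$. Put
\[
n^+=m^+-k,\qquad n^-=m^--k-6 .
\]
By (T2), $E^\pm$ intersects $\sigma_i^{-1}(\beta)+(0,n^\pm)$. Now apply
the map $\psi\sigma_i$, which commutes with integer translations. It
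takes $e_i\sigma_i(U_i)$ to $U_j$, and $\sigma_i^{-1}(\beta)$ into $R$.
Therefore $U_j$ intersects both horizontal rays $R+(0,n^\pm)$. By
(\ref{ray}) the points of intersection belong to the head of $U_j$, and so
\[
w_j\ge n^+-n^-=m^+-m^-+6\ge w_i+2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
By Lemma \ref{prob}(a), the probability that at least $n/4$ of the first
$n$ gates are not good is at most $2^n(8\delta)^{n/4}$.

Call a family of pairs $i<j$ in $\{1,\dots,n\}$ {\it non crossing} if all
their endpoints are distinct, and any two of the intervals $[i,j]$ are
nested or disjoint. Such a family is determined by its set of left
endpoints and its set of right endpoints, so there are at most $3^n$ of
them. Fix one with $m$ pairs, and order the pairs by increasing length.
The endpoints of each pair lie outside the intervals of all the previous
pairs. By Lemma \ref{prob}(b), the probability that none of the $m$ pairs
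is linked is at most $(5\delta)^m$. So a non crossing family of at least
$n/4$ unlinked pairs exists with probability at most
$3^n(5\delta)^{n/4}$.

Both bounds decay exponentially. By the Borel--Cantelli lemma, almost
surely neither event occurs for large $n$. For such $n$, list the good
gates in $\{1,\dots,n\}$ in increasing order. As long as the list has two
adjacent entries which are not linked, delete both of them. When a pair
is deleted, no entry remains between its endpoints, so the deleted pairs
form a non crossing family. There are thus fewer than $n/4$ of them, and
more than $3n/4-n/2=n/4$ gates remain.

In the final list any two adjacent gates are linked. Its last entry $j$
is at least $n/4$, and Lemma \ref{gain} gives $w_j\ge2(n/4-1)$.
\end{proof}

\subsection{Proof of the Edge Theorem.}
By the law of large numbers $t_n/n\to1/\kappa$ almost surely. So
Proposition \ref{growth} gives a sequence of good gates $j\to\infty$ along
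which $\liminf w_j/t_j\ge\kappa/2$. By (\ref{lln}) we can pass to a
subsequence on which $P_j^\pm/t_j$ converge to points $v^\pm\in\cB$. As
$a_j-1\le x(P_j^\pm)\le a_j$, (\ref{lln}) also shows that both $v^+$ and
$v^-$ maximize $x$ on $\cB$. Their distance is at least $\kappa/2$. This
is the required edge.

The other statements follow from convexity. If $\cB$ had a corner, the
interior of its cone of outer normals would contain an integer vector
$p$. The support line with normal $p$ would then touch $\cB$ at a single
point, which we have excluded. So each boundary point has a unique
support line, and $\partial\cB$ is $C^1$.

Along an arc of $\partial\cB$ which is not itself a segment, the normal
is continuous and non constant. It therefore has a rational direction at
an interior point of the arc. This point lies on an edge, so the arc
contains a segment.

Finally, the set of extreme points of a planar convex body is closed. We
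have just seen that it contains no arc. It has no isolated points, since
such a point would be a corner between two segments. Hence it is a Cantor
set. \qed

\begin{remark}
The proof applies to any composition of independent identically
distributed elements of $\cG$ with $\EXP\|f_1-{\rm id}\|<\infty$ whose
law has $\cH$ in its support. In that case $\cB$ is defined by
(\ref{lln}).
\end{remark}

\section{Fluctuations.}\label{fluct}

\subsection{Joining of trajectories.}
We show that the inclusion in (\ref{sub}) can be reversed up to a small
error. Unless stated otherwise, all times in this section are integers.

\begin{lemma}\label{join}
Let $\gamma\ni z$ and $\gamma'\ni z'$ be continua, and let $T\ge1$. The
following holds outside an event of probability at most $Ce^{-cT}$. If
$\phi_{0,j}(\gamma)$ and $\phi_{j,T}^{-1}(\gamma')$ have diameter at
least $1$ for $0\le j\le T$, then there is $q\in\Z^2$ such that
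\[
\phi_{0,T}(\gamma)\cap(\gamma'+q)\ne\emptyset,\qquad|z-z'-q|\le CT .
\]
\end{lemma}

\begin{proof}
For $\lambda=(\xi,\eta)\in[0,1]^2$ let $\alpha_\lambda\in\cH$ be the
first of the two shears
\[
(x,y)\mapsto\bigl(x,\,y+\tfrac1{10}\sin2\pi(x-\xi)\bigr),\qquad
(x,y)\mapsto\bigl(x+M\sin2\pi(y-\eta),\,y\bigr)
\]
followed by the second. By a {\it piece} we mean a continuum which lies
in a closed disc of radius $1/4$, contains its center and meets its
boundary. The image of a piece under $\alpha_\lambda$ has height at most
$1$.

We claim that if $M$ is large, then for every piece this image has width
at least $10$ for a set of $\lambda$ of measure at least $9/10$. Take two
points of the piece at distance $1/4$. After the first shear their
ordinates $y,y'$ satisfy $0<|y-y'|<1/2$ for almost every $\xi$. So
$\sin2\pi(y-\eta)-\sin2\pi(y'-\eta)\ne0$ for almost every $\lambda$. This
expression is continuous in $\lambda$ and in the pair of points, and the
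pairs form a compact set modulo $\Z^2$. Hence for some $c>0$, independent
of the pair, its absolute value exceeds $c$ on a set of measure at least
$9/10$. The claim follows, and we fix such an $M$.

Define $\tilde\alpha_\lambda$ in the same way with the roles of $x$ and
$y$ exchanged. Apply Lemma \ref{mark} to
$g_\lambda=\tilde\alpha_\lambda^{-1}\alpha_\lambda$ and the uniform
measure. Take $\eps$ so small that at every marked step
\begin{equation}\label{close}
\|\tilde\alpha_{\lambda_j}f_j\,\alpha_{\lambda_j}^{-1}-{\rm id}\|\le1 .
\end{equation}

Let $A_j$ be the component of $\phi_{0,j-1}(z)$ in the intersection of
$\phi_{0,j-1}(\gamma)$ with the closed disc of radius $1/4$ about this
point. Define $A_j'$ in the same way from $\phi_{j,T}^{-1}(z')$ and
$\phi_{j,T}^{-1}(\gamma')$. Call a marked step {\it forward bad} if $A_j$
is a piece and $\alpha_{\lambda_j}(A_j)$ has width less than $10$. Call
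it {\it backward bad} if $A_j'$ is a piece and
$\tilde\alpha_{\lambda_j}(A'_j)$ has height less than $10$.

Given the earlier steps and labels, a step is marked and forward bad with
probability at most $\kappa/10$. The same bound holds for backward bad
steps, given the later steps and labels. By Azuma's inequality, outside an
event of probability $Ce^{-cT}$ there are more than $\kappa T/2$ marked
steps $j\le T$, and at most $\kappa T/5$ bad steps of each kind. We may
also assume that $\Delta_1+\dots+\Delta_T\le CT$.

Choose a marked step $j$ which is not bad. By the condition on the
diameters and (T1), $A_j$ and $A_j'$ are pieces. By (\ref{close}) the
continuum $\tilde\alpha_{\lambda_j}f_j(A_j)$ has width at least $8$ and
height at most $3$. The continuum $\tilde\alpha_{\lambda_j}(A_j')$ has
width at most $1$ and height at least $10$. By (T2) the first meets an
integer translate of the second. So $f_j(A_j)$ meets $A_j'+q$ for some
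$q\in\Z^2$. Then $\phi_{0,T}(\gamma)$ meets $\gamma'+q$, and
$|z-z'-q|\le\Delta_1+\dots+\Delta_T+1$.
\end{proof}

\begin{corollary}\label{sum}
Let $r\le s$ and $s+T\le t$. Condition on the steps outside $(s,s+T]$,
and fix $u\in K_{r,s}$ and $v\in K_{s+T,t}$. Then
\[
\PROB\{\dist(u+v,K_{r,t})>CT\}\le Ce^{-cT}.
\]
\end{corollary}

\begin{proof}
Choose $z,z'$ with $\phi_{r,s}(z-u)=z$ and $\phi_{s+T,t}(z')=z'+v$. Apply
Lemma \ref{join} on the interval $[s,s+T]$ to
\[
\gamma=\phi_{r,s}\bigl(z-u+B(1)\bigr),\qquad
\gamma'=\phi_{s+T,t}^{-1}\bigl(z'+v+B(1)\bigr).
\]
All images and preimages of these sets have area $\pi$, so the condition
on the diameters holds. We obtain a trajectory from $z-u+B(1)$ at time
$r$ to $z'+q+v+B(1)$ at time $t$. Its displacement differs from $u+v$ by
at most $|z-z'-q|+2$.
\end{proof}

\begin{corollary}\label{defect}
The functions $D_{r,s,t}=h_{r,s}+h_{s,t}-h_{r,t}$ are non negative, and
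$\EXP D_{r,s,t}(\ell)^2\le C$ for all $r\le s\le t$ and $\ell\in S^1$.
\end{corollary}

\begin{proof}
The sign is given by (\ref{sub}). Let
$\Sigma=\Delta_{s+1}+\dots+\Delta_{s+T}$. If $s+T>t$, then
$D_{r,s,t}\le2\Sigma$. Otherwise $h_{s,t}\le\Sigma+h_{s+T,t}$, and we
apply Corollary \ref{sum} to points $u,v$ at which the scalar product
with $\ell$ is maximal. In both cases
$\PROB\{D_{r,s,t}(\ell)>CT\}\le Ce^{-cT}$ for every $T\geq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(b)]
The sequence $m_n=\EXP h_{0,n}(\ell)$ is subadditive, so
$m_n\ge nh_\cB(\ell)$ by (\ref{lln}). By Corollary \ref{defect},
$m_{2n}-C_0\ge2(m_n-C_0)$ for some constant $C_0$. Iterating, and using
(\ref{lln}) again, we get
\begin{equation}\label{mean}
nh_\cB(\ell)\le\EXP h_{0,n}(\ell)\le nh_\cB(\ell)+C_0 .
\end{equation}
For real $t\in[n,n+1]$ we have $|h_{0,t}-h_{0,n}|\le\Delta_{n+1}$, and
the statement follows.
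\end{proof}

\subsection{Almost sure estimates.}
Here we prove Theorem \ref{t2}(a). Let $T=\lceil C_1\log n\rceil$ with a
large constant $C_1$. By the Borel--Cantelli lemma, almost surely for all
large $n$ each $\Delta_j$ with $j\le2n$ is at most $\log n$, and any $T$
consecutive ones among them have sum at most $CT$. In particular
$\Omega_t$, $\cW_t$ and $\cK_t$ move by at most $\log n$ during
$[n,n+1]$, so it is enough to consider $t=n$.

It also follows that the sets $K_{r,s}$ with $s\le n$ have $1$-nets of at
most $n^3$ points. Apply Corollary \ref{sum} to all pairs of points from
such nets in $K_{r,s}$ and $K_{s+T,t}$. The total probability of failure
is at most $Cn^9e^{-cT}$, which is summable if $C_1$ is large. Thus,
almost surely for all large $n$,
\begin{equation}\label{super}
K_{r,s}+K_{s,t}\subset K_{r,t}+B(C\log n),\qquad0\le r\le s\le t\le n .
\end{equation}
(For $t<s+T$ this follows directly from the bound on sums of $\Delta_j$.)
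The rest of the proof has three steps.

\smallskip
{\it Step 1: $d_H(K_{0,n},\cK_n)\le C\log^2n$.} We use the
Shapley--Folkman lemma (\cite{Sch}, Section 3.1): a point of
$\conv A_1+\dots+\conv A_m$, where $A_i\subset\R^2$, is a sum of points
$a_i\in\conv A_i$ with $a_i\in A_i$ for all but at most two $i$.

Write $K_I=K_{s,t}$ for $I=[s,t]$, and let $v\in\cK_n$. We claim that for
each $k$ there is a partition of $[0,n]$ into at most $2k+1$ intervals,
and a decomposition $v=\sum_Iv_I$ with $v_I\in\conv K_I$, in which
$v_I\in K_I$ except for at most two intervals of length at most
$\lceil n/2^k\rceil$. This is trivial for $k=0$. For the inductive step,
cut the exceptional intervals of length greater than $1$ in half. By
(\ref{sub}) the sum of the exceptional terms lies in a sum of at most four
convex hulls, to which we apply the Shapley--Folkman lemma.

For $k=\lceil\log_2n\rceil$ the exceptional intervals have length $1$, so
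that $\dist(v_I,K_I)\le2\log n$. Applying (\ref{super}) at most $2k$ times
gives $\dist(v,K_{0,n})\le C\log^2n$.

\smallskip
{\it Step 2: $d_H(\Omega_n,K_{0,n})\le C\log n$.} Clearly
$\Omega_n\subset\Omega+K_{0,n}$. For the other direction let
$\gamma\subset\Omega$ be a non constant curve, and put
$\gamma_j=\phi_{0,j}(\gamma)$.

Almost surely $\diam\gamma_j\ge1$ for all large $j$. Indeed, fix a small
$\eps>0$. By (\ref{shape}), for large $j$ the set swept by the curve
during $[j,(1+\eps)j]$ contains $(1+\eps/2)j\,\partial\cB$. By the law of
large numbers for the $\Delta_i$, the diameter of this swept set is at
most $\diam\gamma_j+C\eps j$. Hence
$\diam\gamma_j\ge(\diam\cB-C\eps)j$.

Now let $v$ run over a $1$-net in $K_{2T,n}$, and choose $z'$ with
$\phi_{2T,n}(z')=z'+v$. Apply Lemma \ref{join} on $[T,2T]$ to $\gamma_T$,
with any point $z\in\gamma_T$, and to $\phi_{2T,n}^{-1}(z'+v+B(1))$. As
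before, the probabilities of failure are summable. So almost surely, for
large $n$, the curve $\gamma_n$ comes within $CT$ of $z+v$ for each $v$.
Since $|z|\le CT$ and $K_{0,n}\subset K_{2T,n}+B(CT)$, we get
$K_{0,n}\subset\Omega_n+B(C\log n)$.

\smallskip
{\it Step 3: $\cW_n\subset\cK_n+B(C\log n)$.} Every point of $\cW_n$ is
within $C\log n$ of $K_{0,s}$ for some integer $s\le n$. As
$0\in\conv K_{s,n}$, (\ref{super}) gives
\[
K_{0,s}\subset\conv(K_{0,s}+K_{s,n})\subset\cK_n+B(C\log n).
\]

Since $\Omega_n\subset\cW_n$, the three steps together prove
Theorem \ref{t2}(a). \qed

\subsection{Central limit theorem.}
It remains to prove Theorem \ref{t2}(c). Put
$\bar h_{s,t}=h_{s,t}-\EXP h_{s,t}$. The Hausdorff distance between two
compact convex sets is the uniform distance between their support
functions. In view of parts (a) and (b), it therefore suffices to prove
the following.

\begin{proposition}\label{clt}
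The functions $\bar h_{0,n}/\sqrt n$ converge in distribution in $C(S^1)$
to a centered Gaussian field $\zeta$, and $\Var\zeta(\ell)>0$ for every
$\ell$.
\end{proposition}

\begin{proof}
We work in the Sobolev space $\HH$ of functions on $S^1$ with the norm
\[
\|u\|_\HH^2=\sum_{j\in\Z}(1+|j|)^{6/5}|\hat u(j)|^2 .
\]
This Hilbert space embeds continuously in $C(S^1)$. If $K\subset B(R)$,
then $h_K+h_K''$ is a non negative measure of mass $\int h_K\le2\pi R$.
Hence $|\hat h_K(j)|\le CR(1+|j|)^{-2}$, and $h_K\in\HH$.

We estimate the Fourier coefficients of $D_{r,s,t}$ by this bound when
$|j|>M$. When $|j|\le M$ we use Corollary \ref{defect} and Parseval's
identity. With $M=(t-r)^{2/3}$ this gives
\begin{equation}\label{sob}
\EXP\|D_{r,s,t}\|_\HH^2\le CM^{6/5}+C(t-r)^2M^{-9/5}\le C(t-r)^{4/5}.
\end{equation}

Cut $[0,n]$ at the multiples of $2^k$, and let $S_{n,k}$ be the sum of
$\bar h_{s,t}$ over the resulting intervals $[s,t]$. The difference
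$S_{n,k}-S_{n,k+1}$ is a sum of at most $n/2^k$ independent terms of the
form $D_{r,s,t}-\EXP D_{r,s,t}$ with $t-r\le2^{k+1}$. By (\ref{sob}),
\[
\EXP\|S_{n,k}-S_{n,k+1}\|_\HH^2\le Cn2^{-k/5}.
\]
Since $S_{n,k}=\bar h_{0,n}$ for $2^k\ge n$, summation yields
\begin{equation}\label{approx}
n^{-1}\EXP\|\bar h_{0,n}-S_{n,k}\|^2_\HH\le C2^{-k/5}
\qquad\text{for all }n,k .
\end{equation}

For fixed $k$, apart from its last term, $S_{n,k}$ is a sum of independent
identically distributed centered square integrable elements of $\HH$. By
the central limit theorem in Hilbert space, $S_{n,k}/\sqrt n$ converges in
distribution to a centered Gaussian element $\zeta_k$. By (\ref{approx})
the laws of $\zeta_k$ form a Cauchy sequence in the Prokhorov metric.
Their limit is the law of a centered Gaussian element $\zeta$, and
$\bar h_{0,n}/\sqrt n$ converges to $\zeta$ in distribution. The same
estimate shows that
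\[
\Var\zeta(\ell)=\lim_{n\to\infty}n^{-1}\Var h_{0,n}(\ell).
\]

To bound this limit from below, recall that $h_\cB(\ell)>0$. Choose an
integer $L$ with $Lh_\cB(\ell)\ge2C_0+2$. For $0\le i<\lfloor n/L\rfloor$
let $Y_i$ be the conditional expectation of $\bar h_{0,n}(\ell)$ given the
steps in $(iL,(i+1)L]$. The $Y_i$ are the projections of
$\bar h_{0,n}(\ell)$ onto mutually orthogonal subspaces, so
\[
\Var h_{0,n}(\ell)\ge\sum_i\EXP Y_i^2 .
\]
By Proposition \ref{support}, the event
$\|\phi_{iL,(i+1)L}-{\rm id}\|\le1$ has a positive probability $p_0$, the
same for all $i$. On this event (\ref{sub}) and (\ref{mean}) give
\[
Y_i\le1+(n-L)h_\cB(\ell)+2C_0-nh_\cB(\ell)\le-1 .
\]
Thus $\EXP Y_i^2\ge p_0$, and $\Var\zeta(\ell)\ge p_0/L>0$.
\end{proof}

\end{document}
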